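# Global surfaces of section of arbitrary genus from linking of periodic Reeb orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the periodic orbits of a Reeb flow on a rational homology 3-sphere that bound a global surface of section with bounded return time. The surface may have any genus, the contact form may be degenerate, and the dynamical conditions involve only periodic orbits. Criteria of this kind, starting with that of Hryniewicz and Salomão for disks in the tight 3-sphere, were previously limited to genus zero.

## 1. Introduction

Throughout, $M$ is a closed connected oriented 3-manifold with $b_1(M)=0$, and $\lambda$ is a contact form with $\lambda\wedge d\lambda>0$. Write $\xi=\ker\lambda$, $R$ for the Reeb field, $\phi^\tau$ for its flow, and $\mathcal A(\gamma)=\int_\gamma\lambda$.

A *global surface of section* is a compact connected embedded surface that is bounded by periodic orbits, has interior transverse to $R$, and meets every trajectory in both forward and backward time.

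For a null-homologous simple periodic orbit $P$, put $y(\gamma)=\operatorname{lk}(\gamma,P)$. Let $\rho(P)$ be the rotation number of the linearized flow along $P$ in the Seifert framing, in turns per period.

### Known results

Hryniewicz and Salomão [HS1] treated nondegenerate tight forms on $S^3$. They showed that $P$ bounds a disk-like global surface of section if and only if it is unknotted, $\operatorname{sl}(P)=-1$, $\mu_{CZ}(P)\ge3$, and every orbit of index 2 is linked with $P$. In [HS2] they removed nondegeneracy from the sufficiency statement and extended it to lens spaces.

The most general result of this kind is due to Hryniewicz, Salomão and Wysocki [HSW], on any closed 3-manifold. Suppose a link of periodic orbits binds a *planar* supporting open book and has positive indices in the page framing. If all other periodic orbits have nonzero intersection number with the pages, then the link bounds a global surface of section. When $\xi$ is trivial, only orbits in a finite range of indices need to be tested.

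These proofs realize the pages as holomorphic curves. That method fails for genus $g>0$, where a page has Fredholm index $2-2g\le0$.

In positive genus the available criterion is the Schwartzman–Fried–Sullivan criterion [Hr], which requires positive linking for *all invariant measures*. Other results assemble surfaces from disks under dynamical convexity [HSS], or find sections with unprescribed boundary for generic forms [CDHR, CM].

### New results

**Theorem 1.** *Let $\lambda$ be any contact form on $M$, and let $P$ be a simple periodic orbit. Then $P$ bounds a global surface of section with bounded return time if and only if the following hold.*

* *(a) $P$ is the binding of an open book supporting $\xi$. Let $g$ be the genus of its pages.*
* *(b) $\rho(P)>0$.*
* *(c) Every periodic orbit $\gamma\subset M\setminus P$ has $y(\gamma)\ge1$.*
* *(d) The periodic orbits in $M\setminus P$ with $y(\gamma)\le g$ have bounded periods.*

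*In this case $P$ binds an open book all of whose pages are global surfaces of section.*

In the setting of [HS1], this answers the question of that paper for every knot type.

**Corollary 2.** *Let $\lambda$ be a nondegenerate tight contact form on $S^3$, and let $P$ be a simple periodic orbit of Seifert genus $g$. Then $P$ bounds a global surface of section if and only if:*

* *$P$ is fibered, $\operatorname{sl}(P)=2g-1$ and $\mu_{CZ}(P)\ge3-4g$;*
* *all other periodic orbits link positively with $P$, and only finitely many have linking number at most $g$.*

The new content is sufficiency for every $g\ge1$. For $g=0$, condition (d) is vacuous given (c), and sufficiency follows from [HS2] or [HSW, Theorem 1.14], which test fewer orbits. I do not know whether (d) follows from (a)–(c) when $g\ge1$. That question seems related to the local Weinstein conjecture of [HL].

### Method

We show that (a)–(d) force every invariant measure to link positively with $P$. In place of holomorphic pages we use $N$ consecutive curves counted by the $U$-map of embedded contact homology (ECH).

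Section 3 produces such curves, with total energy $O(N)$ and with ends that link $P$ at most $g$ times. Section 4 modifies $\lambda$ near $P$ so that this construction applies. Section 5 shows that a non-periodic ergodic measure crosses the curves at a rate proportional to $N$. This is impossible if its linking with $P$ is nonpositive.

The use of $U$-curves as transverse surfaces goes back to [CGHP, CDR]. ECH was combined with the invariant-measure criterion in [CDHR]. The linking filtration is due to Hutchings [Hu2].

## 2. Tools

### 2.1 Invariant measures

Let $P$ be null-homologous. Choose a closed 1-form $\eta$ on $M\setminus P$ that represents $y$ and is an angular form near $P$. Then $\eta(R)$ is bounded. For an invariant probability measure $\mu$ on $M\setminus P$, put $y(\mu)=\int\eta(R)\,d\mu$.

**Theorem A** ([Hr]). *If $\rho(P)>0$ and $y(\mu)>0$ for all such $\mu$, then $P$ binds an open book whose pages are global surfaces of section. If $P$ is nondegenerate and bounds a global surface of section, then $\rho(P)>0$.*

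**Lemma 3.** *A global surface of section $\Sigma$ bounded by $P$ has bounded return time if and only if $\rho(P)>0$.*

*Proof.* By Stokes' theorem, each crossing of $\Sigma$ contributes $+1$ to $y$. If the return time is at most $\tau_0$, a trajectory of duration $\tau$ in $M\setminus P$ crosses $\Sigma$ at least $\tau/\tau_0-1$ times. Letting trajectories tend to $P$ gives $\rho(P)\ge\mathcal A(P)/\tau_0$.

Conversely, if $\rho(P)>0$, trajectories starting near $P$ cross $\Sigma$ within a uniform time. Elsewhere the hitting time is bounded, by transversality and compactness. ∎

### 2.2 Embedded contact homology

We use ECH over $\mathbb Z/2$ in the zero homology class; see [Hu1]. In this subsection contact forms are nondegenerate.

**(E1) Generators.** A generator is a null-homologous product $\alpha=\prod\gamma_i^{m_i}$ of distinct simple orbits, with $m_i=1$ if $\gamma_i$ is hyperbolic. For framings $e$ of the orbits, its index is
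$$I(\alpha)=c_e(\alpha)+Q_e(\alpha)+\sum_i\sum_{k=1}^{m_i}CZ_e(\gamma_i^k).$$
Here $c_e$ is the relative Chern number of $\xi$ on a spanning chain, and $Q_e$ is the linking number of $\alpha$ with its push-off along $e$.

**(E2) The $U$-map.** Take a generic cylindrical almost complex structure $J$ on $\mathbb R_s\times M$ and a generic $z\in M$. The chain map $U$ has degree $-2$ and counts $J$-holomorphic currents through $(0,z)$. A current $C$ from $\alpha$ to $\alpha'$ has energy $\int_Cd\lambda=\mathcal A(\alpha)-\mathcal A(\alpha')\ge0$. Its area form is $ds\wedge\lambda+d\lambda$, and both terms are nonnegative.

**(E3) The tower.** Taubes [T2] identifies ECH and its $U$-map with the monopole Floer homology $\check{HM}_*(-M,\mathfrak s_\xi)$. The image of $\overline{HM}_*$ in this group is spanned by nonzero homogeneous classes $\sigma_N$, $N\ge0$, with $U\sigma_{N+1}=\sigma_N$ [KM].

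**(E4) Cobordisms.** Let $W$ be an exact symplectic cobordism between rational homology spheres, with convex end $M_+$ and concave end $M_-$. A class $A\in H_2(W)$ gives a map
$$\Phi_A:ECH(M_+)\to ECH(M_-).$$
It is the monopole map of the spin-c structure $\mathfrak s_\omega+PD(A)$, and has the following properties.

* It raises $I$ by $\langle c_1(W),A\rangle+A\cdot A$ [KM, CG].
* Fix an admissible $J$ on the completion, generic on the ends. Below any given action, $\Phi_A$ is induced by a chain map whose coefficient from $\alpha$ to $\alpha'$ vanishes unless a broken $J$-holomorphic current joins them [HT, Theorem 1.9].
* If $b_1(W)=b_2^+(W)=0$, the map on $\overline{HM}$ is an isomorphism [KMOS, §2]. Hence each $\sigma_N\in ECH(M_-)$ has a homogeneous preimage.

The theorem in [HT] is stated for the sum over spin-c structures. Its proof obtains broken curves from individual Seiberg–Witten solutions, so it applies to each summand. For the individual maps, see also [CGHR, §3].

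**(E5) Compactness.** Let $J_i\to J$ in $C^\infty_{loc}$. A sequence of $J_i$-holomorphic currents with locally bounded area has a subsequence converging to a $J$-holomorphic current. The convergence holds as currents and locally in the Hausdorff sense [T1, Proposition 3.3]. Isolated intersections of holomorphic curves have positive local index, so they persist under this convergence.

### 2.3 Two linking lemmas

Suppose $P$ is null-homologous with irrational rotation number $\theta$. Following [Hu2], for $\alpha$ not containing $P$ set
$$F(P^m\alpha)=m\theta+y(\alpha).$$

**Lemma 4.** *In the setting of (E4), let $Z$ be an embedded $J$-holomorphic cylinder whose ends are trivial cylinders over such orbits $P_\pm$. Assume $\theta_+\ge\theta_-$ and $Z\cdot H_2(W)=0$. If a holomorphic current runs from $\alpha$ to $\alpha'$, then $F(\alpha)\ge F(\alpha')$. In particular this holds in a symplectization.*

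*Proof.* This is the argument of [Hu2, §5]. The inequality is clear for $Z$ itself. Truncate any other irreducible component $C$ far out on its ends, obtaining links $\zeta_\pm$. Cap them with rational Seifert chains. The resulting closed class has zero intersection with $Z$, so
$$\operatorname{lk}(\zeta_+,P_+)-\operatorname{lk}(\zeta_-,P_-)=C\cdot Z\ge0.$$
By [HWZ], a positive end at $P_+^k$ winds at most $k\theta_+$ times, and a negative end at $P_-^k$ winds at least $k\theta_-$ times. Summing over components proves the claim. ∎

Estimates like the next one are well known; compare [CGHHL].

**Lemma 5.** *For a fixed smooth contact form there is a constant $C$ with the following properties.*

1. *Let $\gamma$ be a periodic orbit. Let $\ell$ be a disjoint loop made of a trajectory of duration $\tau$ and a closing arc. Then $|\operatorname{lk}(\gamma,\ell)|\le C\mathcal A(\gamma)\tau+C'$, where $C'$ depends only on $\gamma$, the length of the arc, and its distance from $\gamma$.*
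2. *If the form is nondegenerate, then $|I(\alpha)|\le C\mathcal A(\alpha)^2$ for all generators.*

*Proof.* The spherical blow-up of the diagonal in $M\times M$ carries a smooth 2-form $\Xi$ with $\operatorname{lk}(a,b)=\int_{a\times b}\Xi$ for disjoint loops [BC]. Let $R_1,R_2$ be the Reeb fields of the two factors. Their sum is tangent to the diagonal, so it lifts smoothly. Thus, in a metric on the blow-up,
$$|\Xi(R_1,R_2)|=|\Xi(R_1,R_1+R_2)|\le C|R_1|.$$

Fix the second point $q$, and integrate $|R_1|$ over an orbit arc of duration one. The result is controlled by one plus the total angle swept by the arc as seen from $q$. Near a closest point, at distance $d$ and time $0$, the angular speed is $O\big((d+\tau^2)/(d+|\tau|)^2\big)$. So the angle is uniformly bounded. This proves (1), and also $|\operatorname{lk}(\gamma,\gamma')|\le C\mathcal A(\gamma)\mathcal A(\gamma')$ for disjoint orbits.

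For (2), fix a unitary connection on $\xi$. Frame each orbit by a unit section $e$ with uniformly bounded covariant derivative. The curvature is exact, so $c_e(\alpha)=O(\mathcal A(\alpha))$. Also $CZ_e(\gamma^k)=O(k\mathcal A(\gamma))$.

It remains to bound the linking number of $\gamma$ with its push-off. Let the push-off tend to $\gamma$. The linking number becomes $\int_{\gamma\times\gamma}\Xi$ plus the integral of $\Xi$ over the annulus swept by the half-circles from $R$ through $e$ to $-R$. It is therefore $O(\mathcal A(\gamma)^2)$. Since periods are bounded below, (2) follows. ∎

## 3. Long $U$-sequences with bounded linking

In this section $P$ is the binding of an open book of genus $g\ge1$ supporting $\xi$. We use tubular coordinates $(x,w)\in\mathbb R/\mathbb Z\times\mathbb C$, with $r=\pi|w|^2$ and $t=\arg w/2\pi$.

By the Thurston–Winkelnkemper construction and Giroux's uniqueness theorem [Gi], $\xi$ has a contact form $\beta$ adapted to an open book of genus $g$ with binding $P$, such that near $P$
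$$\beta=(T-\theta_0r)\,dx+r\,dt,\qquad\theta_0>0\text{ irrational}.$$
Here $t$ extends to the fibration $M\setminus P\to\mathbb R/\mathbb Z$, and $dt\wedge d\beta>0$. After a perturbation outside this invariant neighborhood, $\beta$ is nondegenerate.

**Proposition 6.** *There is a constant $C_0$, and for every large $N$ a number $\theta(N)>0$, with the following property. Let $\lambda'=u\beta$ be nondegenerate, with $0<u<1$. Suppose $P$ is an orbit of $\lambda'$ with irrational rotation number in $(0,\theta(N)]$. Then for generic $J$ and $z$ there are generators $\alpha_0,\dots,\alpha_N$ with*
$$\mathcal A(\alpha_j)\le C_0N,\qquad F(\alpha_j)<g+1,$$
*and holomorphic currents $C_j$ from $\alpha_j$ to $\alpha_{j-1}$ through $(0,z)$, for $1\le j\le N$.*

We obtain the bound on $F$ from an index computation on the $(-1/n)$-surgery along $P$, and transfer it to $M$ by a cobordism.

### 3.1 The surgered manifolds

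Use $f=T-\theta_0r$ as a coordinate on the end of $M\setminus P$. Enlarge this end by allowing $f\ge T$, and call the resulting manifold $X$. Extend $\beta$ by the formula $f\,dx+\theta_0^{-1}(T-f)\,dt$.

For $n\ge0$, consider on the part of $X$ where $f\le T+2$ the form
$$\beta_n=\beta+\big(n(T+2)+2/\theta_0\big)\,dt.$$
Put $\nu=n+1/\theta_0$, $x'=x+nt$ and $r'=\nu(T+2-f)$. On the end, $\beta_n=f\,dx'+r'dt$. Collapse the circles $x'=\text{const}$ at $r'=0$.

This gives a nondegenerate contact form $\beta_n$ on the $(-1/n)$-surgery $M_n$. The core $P_n$ has period $T+2$ and rotation number $1/\nu$. The other periodic orbits are exactly those of $\beta$ in $M\setminus P$.

**Lemma 7.** *For large $n$, every generator of $(M_n,\beta_n)$ with $I+ng(g-1)<n$ has $F<g+1$ and action $O(n)$.*

*Proof.* Write the generator as $P_n^m\alpha$ and put $y=y(\alpha)\ge0$. Let $I_n$ denote the index in $M_n$.

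The meridian of $M_0$ is the meridian of $M_n$ plus $n$ page boundaries. A spanning chain for $\alpha$ in $M_0$ contains $y$ meridian disks. In $M_n$ these are replaced by $y$ new meridian disks and $ny$ pages.

Use the radial framing on the boundary torus. A meridian disk then contributes $1$ to $c_e$, and a page contributes $1-2g$. Each page meets $\alpha$ exactly $y$ times. The Conley–Zehnder terms do not change. Hence
$$I_n(\alpha)=I_0(\alpha)+ny(1-2g)+ny^2.$$
In the page framing, $P_n$ has $c_e=1-2g$, $Q_e=0$ and $CZ_e(P_n^k)=2\lfloor k/\nu\rfloor+1$. Adding the cross term $2my$ gives
$$I_n(P_n^m\alpha)+ng(g-1)=n(y-g)(y-g+1)+2\sum_{k=1}^m\big(\lfloor k/\nu\rfloor+y+1-g\big)+I_0(\alpha).\tag{1}$$

The return time of $\beta_0$ to a page is bounded. By Lemma 5, $|I_0(\alpha)|\le Cy^2$, with $C$ independent of $n$. We show that $F\ge g+1$ forces (1) to be at least $n$.

Suppose $y\ge g+1$. The sum is nonnegative, and $y\le(g+1)(y-g)$. For $n\ge2C(g+1)^2$, expression (1) is at least $\frac n2(y-g)(y-g+1)\ge n$.

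Suppose $y=g-d$ with $0\le d\le g$. Then $F\ge g+1$ means $m\ge(d+1)\nu$. Each value $l=0,\dots,d$ of $\lfloor k/\nu\rfloor$ occurs $n+O(1)$ times, and all later summands are positive. Since
$$\sum_{l=0}^d(l+1-d)=1-\tfrac12d(d-1),$$
expression (1) is at least $2n-O(1)\ge n$.

Thus $F<g+1$. It follows that $y\le g$ and $m<(g+1)\nu$, so the action is $O(n)$. ∎

### 3.2 The cobordism

**Lemma 8.** *For $n\ge1$ there is an exact symplectic cobordism $W$ from $(M_n,\beta_n)$ to $(M,\beta)$, with $b_1(W)=0$, such that:*

1. *$H_2(W;\mathbb Q)$ has a basis of disjoint surfaces $S_1,\dots,S_n$ with $S_j\cdot S_j=-1$ and $\langle c_1(W),S_j\rangle=1-2g$;*
2. *there is an embedded symplectic cylinder $Z$ from $P_n$ to $P$ that is trivial near the boundary and misses every $S_j$.*

*Proof.* We first attach handles along the binding, in a toric version of Gay's construction [Ga]. We then make the form exact.

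*The manifold.* Put
$$f_j=T+j/n,\qquad c(f)=\sum_{j=1}^n\max(f-f_j,0),\qquad K=c(T+2)+2/\theta_0.$$
On $[0,K]_s\times X$ take the symplectic form $\omega=d(\beta+s\,dt)$. On the end it equals $df\wedge dx+dh\wedge dt$, where $h=s+(T-f)/\theta_0$.

Let $W$ be the symplectic cut to the region $h\ge c(f)$. Thus along the edge of slope $j$ we collapse the circles tangent to $\partial_t-j\partial_x$. Consecutive circle classes form an integral basis, so $W$ is smooth.

Near $s=0$, the primitive $\beta+s\,dt$ is smooth on $W$. Near $s=K$, so is the primitive $\beta+(s+\sum f_j)\,dt$, because near the last edge it equals $f\,dx'+(h-c(f))\,dt$. These primitives restrict to $\beta$ and $\beta_n$. Since $\omega^2=2\,ds\wedge dt\wedge d\beta$, the first boundary is concave and the second is convex.

*The surfaces.* At the $j$-th corner there are standard complex coordinates with
$$\pi|w_1|^2-\pi|w_2|^2=f-f_j,\qquad 2\pi t=\arg(w_1w_2).$$
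If $s_j$ is the value of $s$ at the corner, then
$$s-s_j=\pi(j+1/\theta_0)|w_1|^2-\pi(j-1+1/\theta_0)|w_2|^2.$$
The corners are the only critical points of $s$, and they have index two. So $b_1(W)=0$ and $b_2(W)=n$.

Consider the closure of the page $\{s=s_j,\ t=t_0\}$. Near the corner it is the plane $w_1=k_je^{2\pi it_0}\bar w_2$, for a constant $0<k_j<1$. It is therefore a smooth closed symplectic surface of genus $g$. Two such surfaces with different $t_0$ meet only at the corner, with sign $-1$.

Let $S_j$ be the surface with $t_0=0$. The $S_j$ lie in different levels of $s$, and adjunction gives $\langle c_1,S_j\rangle=1-2g$. This proves (1).

*The cylinder.* Choose a smooth function $\tilde c\ge c$ close to $c$. Require $\tilde c>c$ exactly on an interval that contains $[f_1,f_n]$ and has closure in $(T,T+2)$. Also require $\sqrt{\tilde c-c}$ to be smooth near the endpoints of this interval. Set
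$$Z=\{t=\tfrac12,\ h=\tilde c(f),\ T\le f\le T+2\}.$$
This is a smooth cylinder on which $\omega=df\wedge dx$. Near the boundary it coincides with the first or last edge, which is a trivial cylinder. It avoids the corners, and has $t=\frac12$ away from the edges. So it misses every $S_j$.

*Exactness.* By the symplectic neighborhood theorem, $S_j$ has a small disk-bundle neighborhood $D_j$ with convex boundary, disjoint from $Z$. The contact structure on $\partial D_j$ is the field of complex tangencies of a strictly pseudoconvex disk bundle in a holomorphic line bundle of degree $-1$.

This complex surface is minimal, because $g\ge1$. Bogomolov and de Oliveira [BO] proved that a minimal compact complex surface with strictly pseudoconvex boundary has arbitrarily small Stein deformations. Such a deformation preserves $c_1$ and, by Gray's theorem, the boundary contact structure.

Scale down the resulting Liouville form and add a piece of symplectization. This gives an exact symplectic form on $D_j$ that agrees with $\omega$ near $\partial D_j$. Make this replacement for every $j$.

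The new form on $W$ vanishes on each class $[S_j]$, so it is exact. Since $H^1(\partial W;\mathbb R)=0$, it has a primitive agreeing with the given ones near the boundary. ∎

### 3.3 Proof of Proposition 6

Take $n=3N$ and $\theta(N)=1/(n+1/\theta_0)$. Extend $W$ by the part of the symplectization between $\lambda'$ and $\beta$, and extend $Z$ by the cylinder over $P$. Choose an admissible almost complex structure that makes $Z$ holomorphic and equals $J$ on the negative end.

Let $A=-g\sum[S_j]$. Then
$$\langle c_1,A\rangle+A\cdot A=ng(2g-1)-ng^2=ng(g-1).$$
The cobordism is negative definite. By (E4), $\sigma_N=\Phi_A(\sigma')$ for a homogeneous class $\sigma'$, and for large $N$
$$I(\sigma')+ng(g-1)=I(\sigma_0)+2N<n.$$

By Lemma 7, $\sigma'$ is represented by a cycle whose generators have $F<g+1$ and action at most $C_0N$. By (E4), Lemma 4 and exactness, the same holds for $\sigma_N$ in the chain complex of $\lambda'$.

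Since $U^N\sigma_N\ne0$, some generator $\alpha_N$ of this cycle starts a sequence with $\langle U\alpha_j,\alpha_{j-1}\rangle\neq0$ for $1\le j\le N$. Neither $F$ nor the action increases along the sequence. ∎

## 4. Inserting an integrable solid torus

Now let $\lambda$ and $P$ satisfy (a)–(d), with $g\ge1$. Proposition 6 needs a small rotation number. We arrange this by replacing $P$ with a solid torus, without changing the trajectories in $M\setminus P$.

### A normal form

Call a path in $Sp(2)$ *positive* if it rotates every ray with positive speed. Every element of $\widetilde{Sp}(2)$ with positive rotation number is the endpoint of a positive path from the identity.

This is clear for elliptic and central elements. Any other such element is a product of $k\ge1$ half-turns and an element $B$ of rotation number zero. If $B$ is parabolic, conjugate it close to the identity and perturb a half-turn. If $B$ is hyperbolic, its product with a half-turn is a product of two conjugates of a quarter-turn. Positivity is open and the endpoint map is a submersion, so the generator of the path can be taken smooth and periodic.

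By (b), we can therefore choose a symplectic frame along $P$, in the Seifert class, in which the linearized flow is a positive path. Take Darboux coordinates with this frame on a family of transverse disks. Slide the disks along the flow so that $\lambda$ restricts to $r\,dt$ on each. Then, near $P$,
$$\lambda=H\,dx+r\,dt,\qquad H=\mathcal A(P)-r\,q(x,t,\sqrt r),$$
with $q$ smooth and positive. After shrinking the neighborhood, $H>0$ and $H_r<0$.

Every form $H\,dx+r\,dt$ with $H>0$ and $H_r<0$ is contact. Its Reeb field is
$$\frac{\partial_x-H_r\partial_t+H_t\partial_r}{H-rH_r}.\tag{2}$$

### The modified forms

Choose $\eta$ equal to $dt$ in this neighborhood, and fix $\kappa>0$ with $1+\kappa\eta(R)>\frac12$. On $M\setminus P$, the form $\lambda+\kappa\eta$ is contact and has the same oriented trajectories as $\lambda$.

Rename $r+\kappa$ as $r$, so that this form is again $H\,dx+r\,dt$, now for $r>\kappa$. Attach the solid torus $\{r\le\kappa\}$, with core $\hat P$. This gives a pair $(\hat M,\hat P)\cong(M,P)$, in which $M\setminus P$ is the exterior of the torus $\mathbb T=\{r=\kappa\}$. We still write $y$ for linking with $\hat P$, and we put $\Omega=\hat M\setminus\mathbb T$.

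The function $H$ is $C^1$ up to $\mathbb T$. Extend it inward as a $C^1$ function, smooth on $\{r\le\kappa\}$, with $H_r<0$. Arrange that $H=H_0(r)$ with $H_0''\ne0$ for $r\le\kappa/2$. Call the resulting $C^1$ contact form $\hat\lambda$.

Put $\varrho=-H_0'>0$. Fix $0<r_1<r_2<\kappa/2$ with $\varrho(r_1)$ and $\varrho(r_2)$ irrational, and let $V=\{r\le r_1\}$.

For irrational $\theta\in(0,1)$, modify $H_0$ on $[0,r_1/2]$ so that its derivative stays negative and equals $-\theta$ at $0$. Do this with $C^1$ norm bounded independently of $\theta$. Call the resulting form $\lambda^\theta$. It is smooth on $\Omega$ and independent of $\theta$ outside $V$.

**Lemma 9.** *The set $\Omega$ is invariant under the flow of $\lambda^\theta$. Every closed trajectory in $\hat M\setminus\hat P$ has $y\ge1$. Those outside $V$ with $y\le g$ have period at most a constant $T_1$ independent of $\theta$.*

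*Proof.* Since $|H_t|\le C|r-\kappa|$ near $\mathbb T$, formula (2) shows that no trajectory enters or leaves $\mathbb T$. In the exterior, the claims follow from (c) and (d). On $\{0<r\le\kappa\}$ the coordinate $t$ strictly increases along trajectories. On $\{r_1\le r\le\kappa\}$ it does so at a rate bounded below. ∎

**Lemma 10.** *There is a constant $a>0$ such that, for every $\theta$, there are smooth nondegenerate contact forms $\lambda_i$ on $\hat M$ with these properties:*

* *$\lambda_i\to\lambda^\theta$ in $C^1(\hat M)$ and in $C^\infty_{loc}(\Omega)$;*
* *$\hat P$ is an orbit of $\lambda_i$ with rotation number $\theta$;*
* *some diffeomorphism $(\hat M,\hat P)\to(M,P)$ takes $\lambda_i$ to $u_i\beta$, with $0<u_i<a$.*

*Proof.* Smooth $H$ in shrinking neighborhoods of $\mathbb T$. Then multiply the forms by generic functions that tend to $1$ and equal $1$ to infinite order along $\hat P$. This gives the first two properties.

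Fix one smoothing $\lambda_*$ of $\hat\lambda$, with $H>0$ and $H_r<0$. We connect $(M,\lambda,P)$ to $(\hat M,\lambda_*,\hat P)$ in three stages:

1. Interpolate the original $H$ to a positive function that decreases in $r$ and equals $\mathcal A(P)-r$ near $P$.
2. Increase $\kappa$ from $0$ to its chosen value, extending $H$ affinely inward.
3. Interpolate to the function defining $\lambda_*$.

These are smooth families of contact manifolds with transverse core. So $(\hat M,\ker\lambda_*,\hat P)$ is contactomorphic to $(M,\xi,P)$.

By (2), the segment from $\lambda_*$ to $\lambda^\theta$ consists of contact forms whose Reeb fields are bounded independently of $\theta$. The same holds for the segment from $\lambda_*$ to $\lambda_i$, after discarding finitely many $i$.

Gray's isotopy along this segment fixes $\hat P$, where all the kernels agree. The logarithmic derivative of its conformal factor is $\lambda_i-\lambda_*$ evaluated on these Reeb fields. This is uniformly bounded, which gives $a$. ∎

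## 5. Proof of sufficiency

The case $g=0$ is known, so we keep the assumptions of Section 4. By Theorem A and Lemma 3, it suffices to prove $y(\mu)>0$ for every invariant probability measure on $M\setminus P$.

Suppose not. Then some ergodic $\mu$ has $y(\mu)\le0$. By (c), it is not carried by a periodic orbit. Choose a non-periodic point $z\in\operatorname{supp}\mu$ whose forward trajectory equidistributes to $\mu$, and along which $\eta(R)$ has average $y(\mu)$.

Fix a metric on $\hat M$. It determines a complex structure on each contact distribution, and hence a cylindrical almost complex structure $J$ for $\lambda^\theta$. Outside $V$, this $J$ does not depend on $\theta$.

Below, a constant is called *uniform* if it does not depend on $N$, $\theta$ or $i$.

### Step 1. The curves

Fix a large $N$ and an irrational $\theta\in(0,\theta(N)]$, and put $L=aC_0N$. Take $\lambda_i$ from Lemma 10. Choose generic points $z_i\to z$, and generic $J_i\to J$ in $C^0$ and smoothly over $\Omega$.

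Apply Proposition 6 to $\lambda_i/a$ and rescale. We obtain generators $\alpha^i_j$ with action at most $L$ and $F<g+1$. We also obtain currents $C^i_j$ from $\alpha^i_j$ to $\alpha^i_{j-1}$ through $(0,z_i)$.

We pass to subsequences in $i$ freely. The energies of $C^i_1,\dots,C^i_N$ sum to at most $L$. So at least $N/2$ indices $j$ are *good*, meaning that
$$\int_{C^i_j}d\lambda_i\le2aC_0\quad\text{for all }i.$$

By Arzelà–Ascoli, we may assume that the orbits in each $\alpha_j^i$ have fixed multiplicities and converge to closed trajectories of $\lambda^\theta$. All iterates of $\hat P$ are nondegenerate, so a simple orbit converging to a cover of $\hat P$ eventually equals $\hat P$. The other orbits have $y\ge1$, by Lemma 9.

There are no closed trajectories on $\partial V$. Call an orbit *inner* if its limit lies in $V$, and *outer* otherwise. Since $F<g+1$, Lemma 9 gives, for large $i$:

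> **(∗)** Counted with multiplicity, $\alpha^i_j$ has at most $g$ outer orbits. Their total linking with $\hat P$ is at most $g$, and each has action at most $T_1+1$.

### Step 2. Localization

By Stokes' theorem, $\lambda_i$ integrates to at most $L$ over each regular slice of $C^i_j$. So the area of $C_j^i$ over any unit interval of $s$ is at most $2L$. Thus (E5) applies over $\Omega$ to any translates of these currents.

We use two facts about a $J$-holomorphic current of finite area over an open $s$-interval times an invariant open subset of $\Omega$.

* It meets the holomorphic strip over a non-periodic trajectory only at isolated points of the strip. Otherwise, by unique continuation, it would contain the whole strip, which has infinite area.
* If its energy is zero, it is tangent to $\partial_s$ and the Reeb field. It is then a union of cylinders over periodic orbits.

**Claim.** *Let $G\subset\Omega$ be compact and disjoint from all closed trajectories of $\lambda^\theta$ of period at most $L$. Then $C_j^i\cap(\mathbb R\times G)$ lies over a number of unit $s$-intervals that is bounded independently of $i$.*

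Indeed, there is $\epsilon>0$ such that, for large $i$, if $C^i_j$ meets $\{s\}\times G$ then its energy over $(s-1,s+1)$ is at least $\epsilon$. Otherwise translates would converge to a zero-energy current, giving a closed trajectory of period at most $L$ through $G$. The total energy is at most $L$, so the claim follows.

### Step 3. An upper bound for crossings

Let $v$ be either $z$ or a point of $\partial V$. It is recurrent and non-periodic. Apply the Claim to a small compact neighborhood $G$ of $v$, and pass to limits of the finitely many translated pieces.

These limits meet the strip over a short orbit arc through $v$ in finitely many points. So there are a point $v'$ on this arc and a ball $B\subset G$ around $v'$ such that $\mathbb R\times B$ misses every $C^i_j$ for large $i$.

For each time $\tau$ at which the trajectory of $v'$ returns to $B$, close it up by a segment in $B$. Call the loop $\ell_\tau$. When $v=z$, we measure time using the original flow $\phi$. Put
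$$D(\tau)=\operatorname{lk}(\alpha^i_N,\ell_\tau)-\operatorname{lk}(\alpha^i_0,\ell_\tau).$$
For fixed $\tau$ this is independent of large $i$, because the limit orbits miss $\ell_\tau$.

Let $\ell^i_\tau$ be the nearby loop formed from the $\lambda_i$-trajectory of $v'$. Then
$$D(\tau)=\sum_{j=1}^NC^i_j\cdot(\mathbb R\times\ell^i_\tau).\tag{3}$$
There are no intersections over the closing segment. All the others are isolated intersections of holomorphic curves, so they count positively.

Let $p_j\in H_1(V)=\mathbb Z$ be the total class of the inner orbits of $\alpha_j^i$, and put $\Delta p=p_N-p_0$. The inner orbits contribute $\Delta p\cdot y(\ell_\tau)$ to $D(\tau)$.

First take $v\in\partial V$, with $G$ in a thin shell around $\partial V$. Let $d_\tau$ be the degree of $\ell_\tau$ in the $x$-direction. An outer orbit $\gamma$ has linking number $y(\gamma)d_\tau$ with $\ell_\tau$, and $y(\ell_\tau)/d_\tau\to\varrho(r_1)$. From $D(\tau)\ge0$ and (∗) we obtain
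$$\Delta p\ge-g/\varrho(r_1).\tag{4}$$

Now take $v=z$, so that $y(\ell_\tau)/\tau\to y(\mu)\le0$. An outer orbit with limit in $\{r\le\kappa\}$ has uniformly bounded $x$-degree. Its linking number with $\ell_\tau$ is this degree times $y(\ell_\tau)$. For an outer orbit with limit in $M\setminus P$, apply Lemma 5(1) to the original flow. Together with (∗) and (4), this gives
$$\limsup_{\tau\to\infty}\frac{D(\tau)}\tau\le\Delta p\cdot y(\mu)+C\le C_1,\tag{5}$$
where $C$ and $C_1$ are uniform.

### Step 4. A uniform area bound

We show that there is a uniform $C_2$ such that, for good $j$ and large $i$,
$$\operatorname{area}\Big(C^i_j\cap\big((-1,1)\times(M\setminus P)\big)\Big)\le C_2.\tag{6}$$
To discard the large action of the inner orbits, we cut off $\lambda^\theta$ in the integrable region. The construction is that of stabilizing forms in [CV].

Let $\chi$ be a smooth cutoff with values in $[0,1]$. It equals $0$ on $V$, equals $1$ outside $\{r<r_2\}$, and depends only on $r$ in between. On $r_1\le r\le r_2$ put
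$$u=\chi^2(H_0+r\varrho),\qquad b=u'/\varrho',\qquad\Lambda=(u-\varrho b)\,dx+b\,dt.$$
The form $\Lambda$ extends by $0$ over $V$ and by $\lambda^\theta$ outside $\{r<r_2\}$. It is independent of $\theta$. Direct computation gives $d\Lambda=b'\,d\lambda^\theta$ and $|\Lambda|\le C\chi$, and shows that $\Lambda$ takes the value $\chi^2$ on the Reeb field.

Split $\Lambda$ into $\chi^2\lambda^\theta$ and a form of size $O(\chi)$ that vanishes on the Reeb field. The Cauchy–Schwarz inequality then gives, on $J$-complex lines,
$$ds\wedge\Lambda\ge\tfrac12\chi^2\,ds\wedge\lambda^\theta-C\,d\lambda^\theta,\tag{7}$$
with $C$ uniform.

We next adapt $\Lambda$ to $\lambda_i$. Only finitely many tori $\{r=\text{const}\}$ with $r_1<r<r_2$ carry orbits of period at most $L$. Choose $\tilde b$ that is $C^1$-close to $b$, agrees with $b$ near $r_1$ and $r_2$, and is affine near these finitely many radii.

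Let $\tilde\Lambda=\tilde a\,dx+\tilde b\,dt$, where $\tilde a'=-\varrho\tilde b'$ and $\tilde a(r_2)=H_0(r_2)$. Extend it outward by $\lambda^\theta$, and over $V$ by the small closed form $\tilde a(r_1)\,dx$. Then $\tilde\Lambda$ is as $C^0$-close to $\Lambda$ as we wish.

We have $d\tilde\Lambda=k\,d\lambda^\theta$, where $k=\tilde b'$ is extended by $0$ inward and by $1$ outward. The function $k$ is uniformly bounded, and the Claim applies to $\operatorname{supp}dk$. Set
$$\Lambda_i=\tilde\Lambda+k(\lambda_i-\lambda^\theta),\qquad\text{so that}\qquad d\Lambda_i=k\,d\lambda_i+dk\wedge(\lambda_i-\lambda^\theta).$$
By the Claim, the area of $C^i_j$ over $\operatorname{supp}dk$ is bounded in $i$. So the integral over $C_j^i$ of the absolute value of the last term tends to zero.

Take $\tilde\Lambda$ close enough to $\Lambda$, depending on $N$ and $\theta$, and then take $i$ large. By (∗), $\int_{\alpha^i_j}\Lambda_i\le g(T_1+1)+1$. For good $j$, Stokes' theorem now bounds every regular slice:
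$$\int_{C^i_j\cap\{s=s_0\}}\Lambda_i\le g(T_1+1)+2aC_0\sup|k|+2.\tag{8}$$

With the same choices, (7) holds for $\Lambda_i$, $\lambda_i$ and $J_i$ up to an error of at most $1/L$ times the area form. The area of $C^i_j$ over $|s|<1$ is at most $3L$. Integrate the inequality over this part of $C^i_j$ and use (8). This bounds $\int\chi^2\,ds\wedge\lambda_i$ uniformly. Since $\chi=1$ on $M\setminus P$ and the energy is uniformly bounded, (6) follows.

### Step 5. A lower bound for crossings

Let $\mathcal C$ be the set of $J$-holomorphic currents in $(-1,1)\times(M\setminus P)$ that contain $(0,z)$ and have area at most $C_2$. This set does not depend on $N$, and it is sequentially compact by (E5).

There is an open neighborhood $O$ of $z$ such that every member of $\mathcal C$ meets the strip
$$(-1,1)\times\phi^{(-1,1)}(p)\qquad\text{for every }p\in O.$$
Otherwise, take counterexamples with $p\to z$ and pass to a limit current. By Step 2 it has an isolated intersection at $(0,z)$ with the strip through $z$. That intersection persists, which is a contradiction.

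The set $O$ is independent of $N$, and $\mu(O)>0$ because $z\in\operatorname{supp}\mu$.

By (6), for each good $j$ the currents $C^i_j$ converge over $(-1,1)\times(M\setminus P)$ to a member of $\mathcal C$. Consider the loops $\ell_\tau$ of Step 3 for $v=z$. By equidistribution, for large $\tau$ there are at least $\mu(O)\tau/5$ times in $[1,\tau-1]$, pairwise at least $2$ apart, at which the trajectory lies in $O$.

Each of these times gives an intersection with each of the good limit currents. The intersections are isolated because $z$ is not periodic. For fixed $\tau$, they therefore persist in (3) when $i$ is large. All contributions to (3) are positive, so
$$D(\tau)\ge\frac N2\cdot\frac{\mu(O)\tau}5.$$

With (5), this gives $N\mu(O)\le10\,C_1$. But $N$ is arbitrary, while $O$ and $C_1$ do not depend on it. This contradiction proves sufficiency and the last sentence of Theorem 1. ∎

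## 6. Necessity and the corollary

*Necessity in Theorem 1.* Suppose $P$ bounds a global surface of section with return time at most $\tau_0$. Lemma 3 gives (b). Counting crossings gives $y(\gamma)\ge\mathcal A(\gamma)/\tau_0$, which implies (c) and (d).

The same count along long recurrent trajectories gives $y(\mu)\ge1/\tau_0$ for every invariant probability measure on $M\setminus P$. By Theorem A, $P$ binds an open book whose pages are positively transverse to $R$. This open book supports $\xi$, which gives (a). ∎

*Proof of Corollary 2.* Since $P$ is nondegenerate, Theorem A and Lemma 3 show that any global surface of section bounded by $P$ has bounded return time. It remains to translate (a)–(d).

By Etnyre and Van Horn-Morris [EV], a transverse knot in the tight $S^3$ binds a supporting open book if and only if it is fibered and has $\operatorname{sl}=2g-1$.

The Conley–Zehnder index of $P$ in the Seifert framing is $\mu_{CZ}(P)+2\operatorname{sl}(P)$. It is at least $1$ exactly when $\rho(P)>0$. So, given (a), condition (b) reads $\mu_{CZ}(P)\ge3-4g$.

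Finally, a nondegenerate form has only finitely many orbits below any given period. So (d) is equivalent to the stated finiteness condition. ∎
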